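# A Dichotomy for Invariant Synthesis in Parametric Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the synthesis of universally quantified inductive invariants by iterated symbol elimination, a method of Peuter and Sofronie-Stokkermans. We remove their locality assumption on candidate invariants, and we determine exactly when the method terminates over a homogeneous structure $M$ in a finite relational signature. If $M$ is monadically NIP, the method terminates for all systems with finite-valued arrays indexed by $M$, and it decides whether a universal invariant exists. Otherwise it can diverge, and the problem is undecidable. The main step is to prove that, in the first case, the labelled finite substructures of $M$ are well-quasi-ordered.

## 1 Introduction

A safety property of a parametric system is usually proved by exhibiting an inductive invariant that entails it. For systems with arrays the invariant needs quantifiers, and its existence is undecidable in general. We ask over which base theories it can be decided.

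In [PS19], Peuter and Sofronie-Stokkermans strengthen a universal formula step by step using symbol elimination. They prove partial correctness under five assumptions (A1)–(A5). The last one requires every candidate produced during the run to define a local theory extension. They prove termination for order constraints over $\mathbb Q$ in which functions are applied only to quantified variables, so that the number of quantifiers never grows. The later account [PMS23] keeps the five assumptions.

When the number of quantifiers does grow, termination is usually derived from a well-quasi-order (wqo), following [ACJT96]. Ghilardi and Ranise [GR10] and Padon et al. [PIS+16] take the wqo as a hypothesis and verify it for particular theories. For Petri nets with homogeneous data, Lasota [Las16] conjectured that there is no other source of decidability. This is known for graphs, digraphs and strongly homogeneous 3-graphs [LP20].

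In model theory, Braunfeld and Laskowski [BL21], extending a question of Macpherson, conjectured that the finite substructures of a homogeneous monadically NIP structure are well-quasi-ordered and grow at most exponentially in number. Duron, Mählmann and Toruńczyk [DMT26] showed that hereditary graph classes which are wqo with two labels are monadically NIP and have bounded clique-width. By work of Dumas and Lopez [DL26], such classes are then wqo with arbitrary labels. These results start from a wqo. We need to obtain one from monadic NIP, which is impossible for general classes, as the class of paths shows.

**Our contribution.** The main results are the following.

- The method of [PS19] is partially correct without locality assumptions on the property or the candidates (Sect. 4).
- Over a homogeneous structure $M$ in a finite relational signature, it always terminates if and only if $M$ is monadically NIP (Theorem 5). Finite-valued arrays may be read and written at arbitrary, changing positions. The termination theorem of [PS19] is a special case with $M=(\mathbb Q,<)$.
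- Over these structures the existence of a universal invariant is decidable, with no assumption of locality or effectiveness (Sect. 5). Over all other such $M$ it is undecidable (Sect. 6).
- For finite signatures we obtain both implications conjectured in [BL21] that were mentioned above. We also confirm Lasota's conjecture for termination, boundedness and place non-emptiness.

**Illustration.** Let $S(x,y)$ be an existential formula over $M$ and some Boolean arrays. Consider the program

```
while (nondet()) { x := some y with S(x,y) }
```

and the property $x\ne z$. The $n$-th candidate says that no $S$-path of length at most $n$ leads from $x$ to $z$, so the number of quantifiers grows. Over $(\mathbb Q,<)$, nested equivalence relations or a homogeneous tree, the candidates stabilize for every $S$. Over the random graph, or a set with two independent dense orders, there is an $S$ for which they do not.

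Several ingredients are borrowed. We use the characterizations of monadic NIP in [BL21, BL24], and our handling of indiscernible arrays is modelled on [BL21, BL22]. Lemma 8 is a coloured version of the classical fact that overlapping Jordan sets have a Jordan union (see [AM96]). Theorem 10 uses minimal bad sequences [NW63], much as in modular decomposition [AL15]. Counters are simulated on paths in the spirit of [PIS+16, LP20].

*Structure of the paper.* Section 2 fixes the setting. Section 3 treats symbol elimination, and Section 4 presents the algorithm and the main theorem. Section 5 proves termination and decidability, and Section 6 proves the converse. Section 7 concludes.

## 2 Preliminaries

### 2.1 Verification problems

Let $\mathcal T_0$ be a base theory. A system $T=(\Sigma,\mathsf{Init},\mathsf{Update})$ has a finite set $\Sigma$ of additional symbols, with a primed copy $\Sigma'$ for the next state. We treat predicates as Boolean-valued functions. Invariants may use the symbols of $\mathcal T_0$ and those in a given set $\Sigma_P\subseteq\Sigma$.

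As in [PS19, Sect. 5], background axioms concern $\Sigma_P$ only. They form a universal sentence $K$ that is preserved by $\mathsf{Update}$, for instance because it describes constant parameters. We write $\models$ for entailment modulo $\mathcal T=\mathcal T_0\cup\{K\}$.

The formula $\mathsf{Init}$ is universal, and $\mathsf{Update}$ is a finite disjunction of formulae
$$\gamma\ \wedge\ \bigwedge_f\forall\bar x\ \delta_f(\bar x,f'(\bar x)).$$
Here $\gamma$ is ground and $f$ ranges over the symbols of positive arity in $\Sigma$. Each $\delta_f(\bar x,y)$ is quantifier-free, contains no primed symbol of positive arity, and satisfies $\models\forall\bar x\exists y\,\delta_f$. The case definitions in assumption (A3) of [PS19] have this form.

A sentence $I$ is an *inductive invariant* if $\mathsf{Init}\models I$ and $I\wedge\mathsf{Update}\models I'$. The *synthesis problem* asks whether a given universal $\Sigma_P$-sentence $\Psi$ is entailed by some universal inductive invariant over $\Sigma_P$.

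An *array system over a structure $M$* has $\mathcal T_0=\mathrm{Th}(M)$, and $\Sigma$ consists of constants, propositional variables and unary predicates. Several predicates encode one finite-valued array.

An *array system with data* may also have *data functions* $M^n\to M$. In $\mathsf{Update}$ these may occur only in the conjuncts that update data functions, and only with bound variables as arguments. The systems in the termination theorem of [PS19] use only the order of $\mathbb Q$, and are array systems with data over $(\mathbb Q,<)$.

### 2.2 Homogeneous structures

From now on $M$ is a countably infinite structure in a finite relational signature, with arities at most $r$, where $r\ge2$. It is *homogeneous*: isomorphisms between finite substructures extend to automorphisms. Its theory therefore has quantifier elimination and is $\omega$-categorical, so satisfiability can be tested on expansions of $M$ itself.

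Over a finite set $C$ there are finitely many types of each length, and every relation invariant under $\mathrm{Aut}(M/C)$ is definable over $C$. We write $\bar a\equiv_C\bar b$ for equality of types over $C$, and $\mathbb M$ for a large saturated elementary extension of $M$.

$M$ is *monadically NIP* if no expansion of a model of its theory by unary predicates has the independence property. A set or tuple *cuts* an indiscernible sequence if the sequence is not indiscernible over it.

**Fact 1** ([BL21, Theorem 1.1] with its corrigendum; [BL24, Sect. 2.1]). *If $M$ is monadically NIP, the following hold in $\mathbb M$ for sequences of tuples indexed by orders without endpoints.*

- *(DP) No element cuts both of two mutually indiscernible sequences.*
- *(IT) If a set cuts an indiscernible sequence, then one of its elements does.*

*If $M$ is not monadically NIP, there are mutually indiscernible sequences $(\bar a_i)_{i\in\mathbb Q}$ and $(\bar b_j)_{j\in\mathbb Q}$, elements $c_{kl}$ and a formula $\varphi$ such that $\varphi(\bar a_i,\bar b_j,c_{kl})$ holds iff $(i,j)=(k,l)$.*

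A tuple $\bar w$ *splits* a set $X$ over $C$ if there are tuples $\bar x\equiv_C\bar x'$ from $X$ with $\bar x\not\equiv_{C\bar w}\bar x'$. We call $X$ a *$C$-module* if no tuple from its complement splits it over $C$.

**Lemma 2.** *(1) A $C$-module is a $C'$-module for every $C'\supseteq C$.*

*(2) Let $X_1,\dots,X_n$ be disjoint $C$-modules, and let $\bar x_i\equiv_C\bar x_i'$ be tuples from $X_i$. Then $\bar x_1\dots\bar x_n$ and $\bar x_1'\dots\bar x_n'$ have the same type over $C$ together with the complement of $\bigcup_i X_i$.*

*Proof:* For (1), append to both tuples any finite number of elements of $C'$ that lie in the module. For (2), exchange the tuples one at a time. □

A sequence in a quasi-order is *bad* if no term is below a later one. A wqo is a quasi-order without infinite bad sequences. Finite structures with labels in a wqo $\Lambda$ are compared by embeddings that do not decrease labels.

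## 3 Symbol elimination

We apply the hierarchical reduction of [PS19] to $\mathsf{Update}$ alone. It is then exact for every existential formula.

**Lemma 3.** *From an existential $\Sigma_P$-sentence $\chi$ one can compute an existential $\Sigma_P$-sentence $\mathrm{pre}(\chi)$ with the following property. A $\Sigma_P$-model of $\mathcal T$ satisfies $\mathrm{pre}(\chi)$ iff it has an expansion to $\Sigma\cup\Sigma'$ satisfying $\mathsf{Update}\wedge\chi'$.*

*Proof:* We treat each disjunct of $\mathsf{Update}$ separately. Let $\chi=\exists\bar x\,G$, and start from $\gamma\wedge G'$. Working from the inside out, replace each term $f'(\bar t)$, with $f$ of positive arity, by a fresh variable $y$, and add $\delta_f(\bar t,y)$. Next replace by fresh variables all primed constants and all terms headed by a symbol of $\Sigma\setminus\Sigma_P$. For each replaced symbol, add the conditions that equal arguments give equal values. Finally, quantify all variables existentially, expanding Boolean quantifiers.

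An expansion provides witnesses for this sentence. Conversely, witnesses define the replaced symbols on finitely many arguments. Extend the unprimed symbols arbitrarily, and then extend the primed ones using $\forall\bar x\exists y\,\delta_f$. □

## 4 Goal-oriented invariant synthesis

**Algorithm 1.** Put $I_0:=\Psi$. For $n=0,1,2,\dots$:

1. If $\mathsf{Init}\not\models I_n$, return "no invariant".
2. Put $I_{n+1}:=I_n\wedge\neg\mathrm{pre}(\neg I_n)$.
3. If $I_n\models I_{n+1}$, return $I_n$.

By Lemma 3, step 2 adds the weakest constraint which ensures that $I_n$ holds after a transition. Under the assumptions of [PS19], the candidates are therefore equivalent to the ones computed there.

**Theorem 4 (Partial correctness).** *For every base theory, any answer of Algorithm 1 is correct. If $\Sigma_P=\Sigma$, the answer "no invariant" means that a state violating $\Psi$ is reachable.*

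*Suppose that $\mathcal T_0$ is recursively axiomatized and that the test in step 1 is decidable. Then there is an effective version of the algorithm which terminates on the same inputs.*

*Proof:* Let $J$ be a $\Sigma_P$-sentence. By Lemma 3, $J\wedge\mathsf{Update}\models I_n'$ iff $J\models\neg\mathrm{pre}(\neg I_n)$. Taking $J=I_n$ shows that a returned formula is an inductive invariant. It clearly entails $\Psi$.

If $J$ is an inductive invariant entailing $\Psi$, the same equivalence gives $J\models I_n$ for all $n$, by induction. Step 1 then never returns. If $\Sigma_P=\Sigma$, then $\neg I_n$ describes the states from which a violation of $\Psi$ is reachable within $n$ steps.

For the effective version, replace step 3 by $n$ steps of proof search for each entailment $I_k\models I_{k+1}$ with $k\le n$, and return $I_k$ on success. If Algorithm 1 returns $I_k$, all later candidates are equivalent to $I_k$, and a proof is eventually found. Otherwise the two versions behave identically. □

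Assumptions (A1) and (A4) of [PS19] make step 1 decidable. Assumptions (A2) and (A5) are not needed.

We can now state the main result. Termination in (c) refers to Algorithm 1 with its tests answered exactly.

**Theorem 5 (Dichotomy).** *For a countably infinite homogeneous structure $M$ in a finite relational signature, the following are equivalent.*

- *(a) $M$ is monadically NIP.*
- *(b) For every wqo $\Lambda$, the $\Lambda$-labelled finite substructures of $M$ form a wqo.*
- *(c) Algorithm 1 terminates for all array systems over $M$, with or without data, and all $\Psi$.*
- *(d) The synthesis problem for array systems over $M$ is decidable.*

*If these conditions hold, Algorithm 1 is a decision procedure for the problem in (d).*

In particular, an array system over a monadically NIP structure satisfies $\Psi$ in all reachable states iff some universal inductive invariant over $\Sigma$ entails $\Psi$.

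Theorems 10, 11 and 13 prove (a)⇒(b)⇒(c) and (a)⇒(d). Theorem 16 shows that (c) and (d) both fail when (a) does.

## 5 Termination

Throughout this section $M$ is monadically NIP. We first partition $\mathbb M\setminus M$ into modules, each of which needs only finitely many parameters. Compactness then gives a decomposition of $M$ of finite depth, and the wqo follows by induction on that depth.

### 5.1 Gaps

We identify a 1-type over $M$ with its set of realizations in $\mathbb M$. For unions $X,Y$ of such types, write $X\perp Y$ if no tuple from $Y$ splits $X$ over $M$. Equivalently, $\mathrm{tp}(\bar x/M)$ and $\mathrm{tp}(\bar y/M)$ determine $\mathrm{tp}(\bar x\bar y/M)$ for all $\bar x$ from $X$ and $\bar y$ from $Y$. Thus $\perp$ is symmetric.

**Lemma 6.** *(1) If $X\not\perp Y$, then some element of $Y$ cuts an $M$-indiscernible $\mathbb Q$-indexed sequence of $r$-tuples from $X$.*

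*(2) If $X\not\perp Y$, then $p\not\perp q$ for some types $p\subseteq X$ and $q\subseteq Y$.*

*(3) On the 1-types not realized in $M$, the relation $\not\perp$ is an equivalence relation.*

*Proof:* (1) Let $\bar x\equiv_M\bar x'$ be tuples from $X$ with $\bar x\not\equiv_{M\bar y}\bar x'$, where $\bar y$ is from $Y$. Take a Morley sequence $\bar e_1,\bar e_2,\dots$ over $M\bar x\bar x'$ of a coheir of their common type. Both $\bar x,\bar e_1,\bar e_2,\dots$ and $\bar x',\bar e_1,\bar e_2,\dots$ are $M$-indiscernible, and $M\bar y$ cuts one of them.

Extend that one to an $M$-indiscernible sequence indexed by $\mathbb Q$. Its terms lie in $X$. No element of $M$ cuts it, so by (IT) an element of $\bar y$ does. An atomic formula witnesses this, so we may keep just $r$ coordinates, repeating some if necessary.

(2) The element given by (1) splits $X$, so its type $q$ satisfies $X\not\perp q$. Apply the same argument with the two sides exchanged.

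(3) A non-realized type has distinct realizations $x,x'$, and $x\not\equiv_{Mx}x'$. This gives reflexivity.

Suppose that $p\not\perp q$ and $q\not\perp p'$, but $p\perp p'$. By (1) and $M$-invariance, a single realization of $q$ cuts an $M$-indiscernible sequence from $p$ and one from $p'$. These are mutually indiscernible because $p\perp p'$. This contradicts (DP). □

A *gap* is the union of an equivalence class of $\not\perp$. Realized types are orthogonal to everything. Hence, by (2), a gap $Z$ satisfies $Z\perp(\mathbb M\setminus Z)$, which means that $Z$ is an $M$-module.

**Lemma 7.** *For every gap $Z$ there is a finite $C\subseteq M$ such that tuples from $Z$ with the same type over $C$ have the same type over $M$.*

*Proof:* The type of a tuple is determined by the types of its subtuples of length $r$. It therefore suffices to show that $Z^r$ realizes finitely many types over $M$, and to let $C$ separate them.

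Suppose it realizes infinitely many. Then it realizes infinitely many $R$-types over $M$ for some atomic formula $R(\bar x,\bar y)$. By the pigeonhole principle we can choose inductively $\bar x_k,\bar x_k'\in Z^r$ and $\bar m_k$ from $M$ such that
$$R(\bar x_k,\bar m_l)\leftrightarrow R(\bar x_k',\bar m_l)\quad\text{holds for } l<k\text{ and fails for } l=k.$$

Fix a type $p\subseteq Z$. By Ramsey's theorem and finiteness of the signature, we may assume that $(\bar m_k)$ is indiscernible over one realization of $p$. It is then indiscernible over each realization of $p$.

By Lemma 6, each entry $z$ of $\bar x_k\bar x_k'$ cuts an $M$-indiscernible $\mathbb Q$-indexed sequence of $r$-tuples from $p$. Reindex that sequence so that the cut is already visible on the terms with indices $1,\dots,2r$. This is a single first-order condition.

Now shift $\bar m_k$ to position $0$ and take an ultralimit over $k$. We obtain a tuple $\bar z$, a sequence $\mathcal J$ indexed by $\mathbb Z$, and a sequence $\mathcal I_z$ for each entry $z$ of $\bar z$, such that:

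- $\bar z$ cuts $\mathcal J$, and each $z$ cuts $\mathcal I_z$;
- each $\mathcal I_z$ is indiscernible over $\mathcal J$;
- $\mathcal J$ is indiscernible over each single element occurring in any $\mathcal I_z$.

By (IT), $\mathcal J$ is indiscernible over each $\mathcal I_z$, and some entry $z$ cuts $\mathcal J$. This entry cuts the mutually indiscernible sequences $\mathcal I_z$ and $\mathcal J$, contradicting (DP). □

### 5.2 Blocks

Let $C\subseteq M$ be finite. We call the 1-types over $C$ *colours*, and write $X_\alpha$ for the set of elements of $X$ of colour $\alpha$. Let $G(X)$ be the group of automorphisms fixing $M\setminus X$ pointwise. A nonempty set $X\subseteq M\setminus C$ is a *$C$-block* if:

- (B1) any two tuples from $X$ with the same type over $C$ lie in one orbit of $G(X)$;
- (B2) for distinct colours $\alpha,\beta$ occurring in $X$, some element of $X_\alpha$ splits $X_\beta$ over $C$.

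By (B1), a block is a module, and "some" in (B2) can be replaced by "every". Singletons outside $C$ are blocks. A $C$-block disjoint from a finite set $C'\supseteq C$ is a $C'$-block, because within it types over $C$ determine types over $C'$.

**Lemma 8.** *If two $C$-blocks $X,Y$ intersect, then $X\cup Y$ is a $C$-block.*

*Proof:* We may assume that neither contains the other.

*Every colour of $X$ occurs in $X\setminus Y$.* Take $x\in X\setminus Y$, and suppose that $X_\beta\subseteq Y$ for some colour $\beta$ of $X$. By (B2), $x$ splits $X_\beta$. This is impossible, since $Y$ is a module.

*Every colour of $Y$ occurs in $X\cap Y$.* Take $u\in X\cap Y$, and suppose that $Y_\beta\cap X=\emptyset$ for some colour $\beta$ of $Y$. By (B2), $u$ splits $Y_\beta$. By the first claim, some $g\in G(X)$ moves $u$ out of $Y$. Since $g$ fixes $Y_\beta$ pointwise, $gu$ splits $Y_\beta$. This again contradicts the fact that $Y$ is a module.

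So $X\cup Y$ has the same colours as $X$, and it inherits (B2) from $X$.

*Two elements of $X\cup Y$ of the same colour lie in a common block contained in $X\cup Y$.* The only case to consider is $x\in X\setminus Y$ and $y\in Y\setminus X$. Choose $u\in X\cap Y$ of that colour, and $g\in G(X)$ with $gu=x$. Then $gY$ is such a block.

We prove (B1) by induction on the length of the tuples. After applying an element of $G(X\cup Y)$, we may assume that they are $\bar z x$ and $\bar z x'$. Let $B\subseteq X\cup Y$ be a block containing $x$ and $x'$. Some element of $G(B)$ maps $x$ to $x'$ and fixes the entries of $\bar z$ that lie in $B$. It also fixes the other entries. □

A directed union of blocks is a block. Hence, for any $F\supseteq C$, the maximal $C$-blocks disjoint from $F$ partition $M\setminus F$.

Choose finite sets $\emptyset=C_0\subseteq C_1\subseteq\cdots$ with union $M$, such that $C_{j+1}$ realizes every 1-type over $C_j$. Put $G_j=\mathrm{Aut}(M/C_j)$. We define equivalence relations $E_j$ on $M$, starting with equality as $E_0$.

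Let $F_j$ be the union of the $E_j$-classes that meet $C_{j+1}$. The classes of $E_{j+1}$ are the $E_j$-classes contained in $F_j$ and the maximal $C_j$-blocks disjoint from $F_j$. The following hold by induction.

- $E_j$ is $G_j$-invariant. Thus $E_j$ is definable over $C_j$, and $F_j$ over $C_{j+1}$.
- Every $E_j$-class disjoint from $C_j$ is a $C_j$-block. Consequently $E_j\subseteq E_{j+1}$ and $F_j\subseteq F_{j+1}$.
- The classes of $E_j$ and of $E_{j+1}$ are $C_j$-modules.

**Lemma 9.** *There is $d$ with $F_d=M$. In particular, $E_d$ has finitely many classes.*

*Proof:* We interpret the definable relations $E_j$ and $F_j$ in $\mathbb M$ as well. If the claim fails, compactness gives a type $p$ over $M$ disjoint from every $F_j$. It is not realized in $M$. Let $Z$ be its gap, and choose $j$ so that $C_j$ contains the set given by Lemma 7.

Each $E_j$-class $X\subseteq F_j$ is definable over $M$, is disjoint from $p$, and is an $M$-module by Lemma 2. So $X\perp p$. It follows that $Z\cap F_j=\emptyset$.

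Let $a$ realize $p$. It is not $E_{j+1}$-equivalent to any element of $M$, since otherwise it would lie in some $F_k$. As $p$ is finitely satisfiable in $M$, it has a realization $b$ that is not $E_{j+1}$-equivalent to $a$.

By Lemma 7, the colour classes of $Z$ over $C_j$ are exactly the types over $M$ contained in $Z$. Moreover:

1. $Z$ is a $C_j$-module.
2. If $\bar x\equiv_{C_j}\bar x'$ are from $Z$ and $y\in Z$, there is $y'\in Z$ with $\bar xy\equiv_{C_j}\bar x'y'$. Indeed, an automorphism over $M$ maps $\bar x$ to $\bar x'$, and it preserves $Z$.
3. $Z$ satisfies (B2) over $C_j$, by Lemma 6(1).

These are first-order properties of the pair $(\mathbb M,Z)$ with parameters from $C_j$. They pass to a countable elementary substructure $(N,Z_0)$ containing $M\cup\{a,b\}$.

Let $\bar x\equiv_{C_j}\bar x'$ be tuples from $Z_0$. By property 2 and back-and-forth, the map $\bar x\mapsto\bar x'$ extends to a permutation of $Z_0$ preserving types over $C_j$. By property 1, its extension by the identity is an automorphism of $N$. So $Z_0$ is a $C_j$-block of $N$ disjoint from $F_j$.

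By $\omega$-categoricity, $N$ is isomorphic to $M$ over $C_{j+1}$. Hence in $N$, too, every such block lies within one $E_{j+1}$-class. This contradicts the choice of $a,b\in Z_0$. □

### 5.3 A well-quasi-order

**Theorem 10.** *For every wqo $\Lambda$, the $\Lambda$-labelled finite substructures of $M$ form a wqo.*

*Proof:* Consider finite $\Lambda$-labelled sets of $E_j$-classes. Write $A\le_jA'$ if some $g\in G_j$ maps $A$ into $A'$ without decreasing labels. We show by downward induction on $j\le d$ that $\le_j$ is a wqo for every $\Lambda$. The case $j=0$ is the theorem. The case $j=d$ holds because finite products of wqos are wqos.

Let $j<d$, and suppose that $\le_j$ has a bad sequence. Choose one, $(A_n)$, in which each $|A_n|$ is minimal given the earlier terms. Let $\mathcal B$ be the family of proper subsets of the $A_n$, with the inherited labels.

Then $\mathcal B$ is a wqo under $\le_j$. Otherwise, take a bad sequence $(B_k)$ in $\mathcal B$, with $B_k\subsetneq A_{n(k)}$, and choose $k$ with $n(k)$ minimal. The sequence $A_0,\dots,A_{n(k)-1},B_k,B_{k+1},\dots$ is bad, contradicting minimality.

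Since $G_j$ has finitely many orbits on classes, only finitely many $A_n$ have fewer than two members. Discard these. Move each remaining $A_n$ by an element of $G_j$ so that one of its classes meets $C_{j+1}$. That class is also an $E_{j+1}$-class.

For an $E_{j+1}$-class $X$, let $A_n^X$ consist of the members of $A_n$ contained in $X$. By the preceding step this is a proper subset of $A_n$. Label each $X$ for which it is nonempty by $A_n^X\in\mathcal B$.

Apply the induction hypothesis with labels in $\mathcal B$. It gives $n<m$ and $g\in G_{j+1}$ such that, for each of these $X$, some $h_X\in G_j$ witnesses $A_n^X\le_jA_m^{gX}$.

Let $\bar x_X$ list representatives of the classes in $A_n^X$. The tuples $h_X\bar x_X$ and $g\bar x_X$ lie in the $C_j$-module $gX$ and have the same type over $C_j$. By Lemma 2,
$$(h_X\bar x_X)_X\ \equiv_{C_j}\ (g\bar x_X)_X\ \equiv_{C_j}\ (\bar x_X)_X .$$
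By homogeneity, a single $h\in G_j$ agrees with every $h_X$ on $\bar x_X$. It witnesses $A_n\le_jA_m$, a contradiction. □

The next step is the usual wqo argument (cf. [ACJT96, GR10]), adapted to data functions. It uses only condition (b) of Theorem 5.

**Theorem 11.** *Algorithm 1 terminates for every array system with data over $M$.*

*Proof:* Put $\chi_n=\neg I_n$, so that $\chi_n\models\chi_{n+1}$. If the algorithm diverges, there are states $s_n$ on $M$ satisfying $\chi_{n+1}\wedge\neg\chi_n$.

Flatten $\chi_0$ so that data functions are applied only to variables from a tuple $\bar x$ of existentially quantified variables. By the restriction on data functions, the construction in Lemma 3 applies them to nothing else. So all $\chi_n$ can be written with the same $\bar x$, and data functions occur in them only in a fixed finite set of terms over $\bar x$.

Choose witnesses for $\chi_{n+1}$ in $s_n$. Let $A_n$ be a nonempty finite set containing them, the values of the constants, and the values of those terms. Label each element of $A_n$ with:

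- the constants, the variables of $\bar x$ and those terms which denote it;
- the predicates true of it;
- the values of the propositional variables.

There are finitely many labels. By Theorem 10 there is a label-preserving embedding $A_n\to A_m$ for some $n<m$. It carries the witnesses along, so $s_m$ satisfies $\chi_{n+1}$, and hence $\chi_m$. This contradicts the choice of $s_m$. □

### 5.4 Deciding the tests

A *decomposition* of a finite set $A$ is a rooted binary tree of subsets of $A$, with root $A$, in which every inner node is partitioned by its children.

**Lemma 12.** *There is $k$ such that every nonempty finite $A\subseteq M$ has a decomposition with singleton leaves in which, for each node $X$, the tuples from $X$ of length at most $r$ have at most $k$ types over $A\setminus X$.*

*Proof:* Let $k$ be the number of types over $C_{d+1}$ of tuples of length at most $r$. We prove by downward induction on $j\le d$ a variant in which the leaves are the nonempty traces on $A$ of the $E_j$-classes, and types are counted over $C_j\cup(A\setminus X)$. The case $j=0$ is the lemma.

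For $j=d$ any tree works. A type over $C_{d+1}$ determines the $E_d$-class of each entry, and Lemma 2 applies.

For $j<d$, use induction on the number of $E_j$-classes that meet $A$. One class needs only the root. Otherwise move $A$ by an element of $G_j$, as in Theorem 10, so that it meets at least two $E_{j+1}$-classes. Take its decomposition for $j+1$, and replace each leaf $A'$ by its own decomposition for $j$.

Each such $A'$ is the trace of a $C_j$-module. So for $X\subseteq A'$, the type of a tuple from $X$ over $C_j\cup(A'\setminus X)$ determines its type over $C_j\cup(A\setminus X)$. The bound $k$ is therefore preserved. □

Number the types at each node. Label each inner node with a table giving the number of a tuple from the numbers of its two parts and the way they interleave. This is well defined, as one sees by exchanging the parts one at a time. At the root, also record the atomic type belonging to each number.

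Finitely many labels suffice, and one fixed monadic second-order (MSO) interpretation recovers $A$ from the labelled tree. In particular, **$M$ has at most $2^{O(n)}$ substructures of size $n$ up to isomorphism.**

**Theorem 13.** *For array systems over $M$, both tests of Algorithm 1 are decidable. Hence the algorithm decides the synthesis problem.*

*Proof:* We use a theorem of Pouzet [Pou72]: a hereditary class of finite structures in a finite relational signature which is wqo for every finite set of labels has only finitely many minimal forbidden substructures.

By Theorem 10, this applies to the finite substructures of $M$. The labelled trees that decode to such substructures thus form an MSO-definable set. Since MSO is decidable on finite labelled trees [TW68], the MSO theory of the finite substructures of $M$ is decidable.

After Skolemization and a case distinction on the propositional variables, each test asks whether a universal sentence $\theta$ with constants $\bar c$ and unary predicates is satisfiable on $M$. By homogeneity and compactness, this is so iff some atomic type $t$ realized in $M$ has the following property: every finite substructure, with every choice of $\bar c$ of type $t$ in it, can be expanded by unary predicates to satisfy $\theta$.

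There are finitely many $t$, and these are MSO questions. The last claim follows from Theorems 4 and 11. □

## 6 Non-termination and undecidability

Now assume that $M$ is not monadically NIP.

### 6.1 Defining a path

A *grid* consists of a finite set $P$, an element $c$, and sequences of *rows* $(\bar a_i)_{i\in\omega}$ and *columns* $(\bar b_j)_{j\in\omega}$ that are mutually indiscernible over $P$, such that
$$\bar a_i\not\equiv_{Pc\bar b_0}\bar a_0\quad\text{and}\quad\bar b_j\not\equiv_{Pc\bar a_0}\bar b_0\qquad\text{for all }i,j>0.\tag{G}$$
Fact 1 provides a grid. Choose one with $|\bar a_0|+|\bar b_0|$ minimal.

By mutual indiscernibility, $c$ can be shifted to any position $(k,l)$. The product Ramsey theorem and compactness then give a family $\bar a_i,\bar b_j,c_{kl}$ in $M$ with the following properties.

- It is indexed by a countable dense order without endpoints that contains $\mathbb Z$ as a bounded subset.
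- The type over $P$ of a finite subfamily depends only on the relative order of its row indices $i,k$ and of its column indices $j,l$.
- Condition (G) holds for $c=c_{00}$.

Let $P'$ consist of $P$ and of the rows and columns at $r$ indices below $\mathbb Z$ and $r$ indices above $\mathbb Z$. Let $\infty$ be one of the latter indices.

Unary predicates can mark the coordinates of the rows, but do not record which coordinates belong together. The next lemma shows that this can be recovered.

**Lemma 14.** *Write $\bar a_i=(a_i^1,\dots,a_i^m)$. If $\bar a^*=(a^1_{i_1},\dots,a^m_{i_m})$ has integer indices and $\bar a^*\equiv_{P'}\bar a_0$, then $i_1=\dots=i_m$. The same holds for columns.*

*Proof:* Suppose not. Write $\bar a_i=\bar u_i\bar v_i$, where $\bar u$ collects the coordinates $h$ with $i_h$ minimal. Both parts are nonempty.

Arities are at most $r$. By mutual indiscernibility, $\bar a^*$ and $\bar a_{i_1}$ therefore have the same type over $P$, all columns, and all rows outside the interval spanned by $i_1,\dots,i_m$.

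Place copies of the pattern $\bar a^*$ on increasing disjoint intervals. Exchanging them for rows one at a time shows that the sequence of copies has the same type as $(\bar a_i)_{i\in\omega}$ over $P$ and the columns. Within each copy, the indices of the $\bar v$-part exceed the index of the $\bar u$-part. Consequently, for each $i\in\omega$:

$$(\bar v_k)_{i\le k<\omega}\text{ is indiscernible over }P,\text{ the columns, }\bar a_0,\dots,\bar a_{i-1}\text{ and }\bar u_i.$$

We distinguish three cases, keeping $c$ and the columns in each.

1. Suppose $\bar v_0\not\equiv\bar v_1$ over $Pc\,\bar u_0\bar b_0\bar b_\infty$. Then the rows $(\bar v_i)_{i\ge0}$ give a grid over $P\bar u_0\bar b_\infty$.
2. Suppose $\bar v_1\not\equiv\bar v_2$ over $Pc\,\bar u_1\bar b_0$. Then the rows $(\bar v_i)_{i\ge1}$ give a grid over $P\bar a_0\bar u_1$.
3. Otherwise, for all integers $i,j>0$, we have $\bar v_0\equiv\bar v_\infty$ over $Pc\,\bar u_0\bar b_0\bar b_j$ and $\bar v_i\equiv\bar v_\infty$ over $Pc\,\bar u_i\bar b_0$. So (G) remains true when $\bar v_0$ and $\bar v_i$ are replaced by $\bar v_\infty$. The rows $(\bar u_i)_{i\ge0}$ then give a grid over $P\bar v_\infty$.

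Each case contradicts minimality. □

**Lemma 15.** *There are an expansion of $M$ by finitely many constants and unary predicates, distinct elements $e_0,e_1,\dots$, and an existential formula $S(x,y)$ that defines $\{(e_n,e_{n+1}):n\in\omega\}$. Each variable of $S$ is guarded by one of the new predicates, and these predicates occur only as guards.*

*Proof:* From now on all indices are integers. Name the elements of $P'$, and add a predicate for each coordinate of the rows and of the columns. By Lemma 14, being a row and being a column are expressed by guarded quantifier-free formulae.

The type of $(c_{kl},\bar a_i,\bar b_j)$ over $P$ has the form $\tau(\mathrm{sgn}(i-k),\mathrm{sgn}(j-l))$. By (G), $\tau(\cdot,0)$ is not constant. We claim that there is a nonconstant function $g$ on $\{-,0,+\}$ such that each condition $g(\mathrm{sgn}(i-k))=t$ is expressed by an existential formula in $c_{kl}$ and $\bar a_i$.

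If $\tau(\cdot,+)$ or $\tau(\cdot,-)$ is nonconstant, take it as $g$ and use a column from $P'$. Otherwise, $j=l$ holds iff there are two rows with different types over $Pc_{kl}\bar b_j$. This condition is existential, so we can take $g=\tau(\cdot,0)$.

We next define an existential formula $\mathsf{Row}(z,z')$.

- If $\{0\}$ is a level set of $g$, it says that some row is in that level for both $z$ and $z'$. Then $\mathsf{Row}(c_{kl},c_{k'l'})$ holds iff $k=k'$. Put $\varepsilon=0$.
- Otherwise $g$ divides $\{-,0,+\}$ into a lower and an upper interval. The formula says that some row is in the upper level for $z$ and in the lower level for $z'$. Then $\mathsf{Row}(c_{kl},c_{k'l'})$ holds iff $k<k'$. Put $\varepsilon=1$.

Define $\mathsf{Col}$ and $\varepsilon'$ symmetrically. For $n\in\omega$ let
$$e_n=c_{3n,\,3n},\qquad s_n=c_{3n-\varepsilon,\ 3n+3+\varepsilon'},\qquad t_n=c_{3n+\varepsilon,\ 3n+3-\varepsilon'}.$$
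The $e_n$ are distinct, since $\mathsf{Row}$ tells them apart. Mark these three families by predicates $U,V,W$, and let $S(x,y)$ be
$$U(x)\wedge U(y)\wedge\exists s,t\,\big(V(s)\wedge W(t)\wedge\mathsf{Row}(s,x)\wedge\mathsf{Col}(y,s)\wedge\mathsf{Row}(x,t)\wedge\mathsf{Col}(t,y)\big).$$

Suppose that $S(e_n,e_m)$ holds with witnesses $s_k$ and $t_l$. The conditions on $s_k$ give $k\le n$ and $m\le k+1$. Those on $t_l$ give $n\le l$ and $l+1\le m$. Hence $m=n+1$. Conversely, $s_n$ and $t_n$ witness $S(e_n,e_{n+1})$. □

### 6.2 Simulating counters

**Theorem 16.** *Algorithm 1 diverges on some array system over $M$, and the synthesis problem for array systems over $M$ is undecidable.*

*Proof:* We take $\Sigma_P=\Sigma$ and no background axioms. The symbols of $S$ and a further constant $z$ never change. Transitions guess the witnesses of $S$ in auxiliary primed constants.

For divergence, take the program from the introduction, with initial condition $x\neq z\wedge\forall y\,\neg U(y)$. Every $I_n$ holds initially. The state with $x=e_0$ and $z=e_{n+1}$ satisfies $I_n$ but not $I_{n+1}$.

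For undecidability, recall that no algorithm separates the two-counter machines that halt and accept from those that halt and reject, when started with zero counters. Given a machine, we represent its control state by propositional variables and each counter by a constant $x$:

- an increment is $S(x,x')$;
- a decrement is $S(x',x)$;
- the zero branch of a test has guard $x=z$.

Let $\theta$ be the universal sentence saying that $z$ has no $S$-predecessor and that no element has two. The formula $\mathsf{Init}$ asserts $\theta$, the initial control state, and that both counters equal $z$. The property $\Psi$ excludes the accepting state.

If the machine accepts, the system reaches that state along the path of Lemma 15. So no invariant entails $\Psi$.

Suppose that it rejects. Let $N_v(x)$ be the universal formula saying that no $S$-path of length $v+1$ ends in $x$, and that no $S$-path of length less than $v$ leads from $z$ to $x$. Assuming $\theta$, we have:

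- $N_0(z)$ holds;
- $N_v(x)\wedge x=z$ implies $v=0$;
- $N_v(x)\wedge S(x',x)$ implies $v>0$ and $N_{v-1}(x')$;
- $N_v(x)\wedge S(x,x')$ implies $N_{v+1}(x')$, because $x'\neq z$ and $x$ is its only predecessor.

Let $(q_i,v_i,w_i)$ be the finitely many configurations of the run, and let $x,y$ represent the counters. Then
$$\theta\wedge\bigvee_i\big(\mathsf{state}=q_i\wedge N_{v_i}(x)\wedge N_{w_i}(y)\big)$$
is an inductive invariant entailing $\Psi$. It is equivalent to a universal sentence. A decision procedure for the synthesis problem would therefore separate the two sets of machines. □

This completes the proof of Theorem 5.

Some restriction on data functions is necessary. If a function $f:M\to M$ may be read at program variables, the same proof works over every infinite $M$, with $S(x,y)$ defined as $y\ne z\wedge f(y)=x$.

The path also applies to Petri nets with data [Las16]. In these nets tokens carry elements of $M$, and transitions have first-order guards. Together with Theorem 10, the next statement confirms Lasota's dichotomy for the three problems named.

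**Corollary 17.** *If $M$ is not monadically NIP, then place non-emptiness, termination and boundedness are undecidable for Petri nets with data in $M$.*

*Proof:* Let $\theta^+$ be $\theta$ together with uniqueness of $S$-successors. All its variables are guarded. A net can maintain a finite control and registers, as places holding one token.

Our net stores $N$ tuples $(x,y,\bar w)$ that satisfy the matrix of $S$, apart from its guards, and form a path from $z$ to a register $e$. Each coordinate has its own place, kept in several copies. The stored tokens define the predicates, according to the guards. We maintain that $\theta^+$ holds. Initially $N=0$ and $e=z=e_0$, and the constants of $S$ have their values from Lemma 15.

By $\theta^+$, a pointer that follows $S$, reading witnesses from reserved copies, takes exactly $N$ steps from $z$ to $e$. Each coordinate place holds exactly $N$ tokens. So the net can visit all of them by moving one token to an auxiliary place at each step of such a walk, and can restore them in the same way. Nested loops of this kind, on different copies, evaluate $\theta^+$.

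To lengthen the path, the net guesses a new tuple and holds it in registers. It checks $\theta^+$ for the enlarged predicates, and then stores the tuple. If the check fails, it blocks.

Now simulate a counter machine as in Theorem 16, lengthening the path before each step. Every run is faithful until it blocks, and each simulated step takes finitely many transitions. By Lemma 15, some run carries out the whole simulation. So the machine halts iff the halting place can be marked, iff all runs are finite, iff the number of tokens is bounded. □

## 7 Conclusion

Invariant synthesis by symbol elimination is correct without locality of the candidates. Over homogeneous structures in a finite relational signature, monadic NIP is exactly the condition under which it always terminates. It is also exactly the condition under which any algorithm can decide whether a universal invariant exists for array systems.

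**Future work.** We have not extended Theorem 5 to all $\omega$-categorical base theories with quantifier elimination. The proofs of Lemmas 7 and 14 use the bound on arities. The depth $d$ in Lemma 9 comes from compactness, so we give no complexity bounds. Finally, the conjecture of [BL21] also asks whether a wqo *without* labels implies monadic NIP, and our argument does not settle this.
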